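\documentclass[11pt, oneside, a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\cvd}{\hspace*{\fill}$\blacksquare$\par\medskip}

\title{Generic $n$-tuples: a collapse theorem\\ and a family of examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We investigate
generic tuples in Polish groups. We prove that a Polish group $G$ with a
comeagre diagonal conjugacy class in $G^2$ has one in $G^n$ for every
$n$. In other words, generic pairs already give ample generics. For
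commuting tuples there is no such collapse: for each $n\geq 1$, we
use ideas from the study of higher amalgamation to
construct from a cocycle a countable structure having a generic
commuting $k$-tuple of automorphisms exactly when $k\leq n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Generic automorphisms have been studied by many authors (e.g.
\cite{HHLS}, \cite{Iv}, \cite{KR}, \cite{Tr1}), largely because they
allow one to recover the topology of a group from its algebraic
structure. Their existence is governed by a hierarchy of amalgamation
properties, with one level for each length of tuple. Here we determine
at which levels this hierarchy can break down. First we fix the
terminology.

A Polish group $G$ acts on $G^n$ by
$$s\cdot(g_1,\ldots,g_n)=(sg_1s^{-1},\ldots,sg_ns^{-1}),$$
and the orbits are called \emph{diagonal conjugacy classes}. An
$n$-tuple is \emph{generic} if its class is comeagre in $G^n$. The group
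$G$ has \emph{ample generics} if it has a generic $n$-tuple for every
$n\geq 1$. The $k$-tuples of pairwise commuting elements form a closed
invariant subset of $G^k$, which we identify with $\Hom(\Z^k,G)$. A
\emph{generic commuting $k$-tuple} is one whose class is comeagre in
$\Hom(\Z^k,G)$.

Kechris and Rosendal~\cite{KR}, extending~\cite{HHLS}, proved that if
$G$ has ample generics, then every subgroup of index less than
$2^{\aleph_0}$ is open and every homomorphism from $G$ to a separable
topological group is continuous. They also proved the following
criterion (see also~\cite{Iv}). Let $\mathcal K$ be a Fra\"iss\'e class
with limit $M$, and let $\mathcal K_p^n$ be the class of members of
$\mathcal K$ equipped with $n$ partial automorphisms. Then $\Aut(M)$ has
a generic $n$-tuple if and only if $\mathcal K_p^n$ has the joint
embedding property and the weak amalgamation property.

The first two levels of the hierarchy are known to be different.

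\begin{ex}\label{ex:Q}
The group $\Aut(\Q,<)$ has a generic element, by a theorem of
Truss~\cite{Tr1}. It has no generic pair, by a theorem of Hodkinson
(see~\cite{Tr2}).
\end{ex}

Generic pairs have since been ruled out for many other ordered
structures (see~\cite{KM}, \cite{Si}, \cite{Sl}). All these obstructions
appear at $n=2$. This leaves the problem of whether, for some $n\geq 2$,
a Polish group can have a generic $n$-tuple and no generic
$(n+1)$-tuple. As far as we know the problem has remained open, even for
automorphism groups of countable structures. The picture for commuting
tuples is similar. The homeomorphism group of the Cantor set has ample
generics~\cite{Kw} and no generic commuting pair~\cite{Ho}, but we know
of no earlier example where the first failure occurs at a higher level.

The two questions have opposite answers.

\begin{theorem}\label{thm:collapse}
A Polish group with a generic pair has ample generics. More precisely,
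if $(g,h)$ is a generic pair, then
$(g,\,hgh^{-1},\,\ldots,\,h^{n-1}gh^{-(n-1)})$ is a generic $n$-tuple
for every $n\geq 1$.
\end{theorem}

\begin{theorem}\label{thm:family}
For every $n\geq 1$ there is a countable homogeneous structure $M_n$
such that $\Hom(\Z^k,\Aut(M_n))$ has a comeagre class for
$1\leq k\leq n$, and has no dense class for $k>n$.
\end{theorem}

In addition, Proposition~\ref{prop:golod} shows that the analogue of
Theorem~\ref{thm:collapse} for non-meagre classes is false.

Our approach to Theorem~\ref{thm:family} comes from the work of Pastori and Spiga~\cite{PS}, who
studied the amalgamation hierarchy of stable theories by means of
permutation groups and permutation modules. The proof of Theorem~\ref{thm:collapse} has a parallel in that
paper, in the principle that uniqueness up to one level gives
existence at the next (there it is a theorem of Goodrick and
Kolesnikov). In our setting, uniqueness of the generic $n$-tuple
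provides an element of $G$ carrying one face of an $(n+1)$-tuple onto
another. This element folds the tuple into a pair, so that we recover
uniqueness as well. The words in Theorem~\ref{thm:collapse} are familiar
from embeddings into two-generator groups~\cite{HNN}.

For Theorem~\ref{thm:family} we use the main idea of~\cite{PS}: the exactness of the cochain
complex of a simplex solves all amalgamation problems below a prescribed
level, while at that level a sum whose terms cancel in pairs gives an
obstruction. In~\cite{PS} the cocycles have coefficients in
$\mathbb F_2$ and form the kernel of a finite cover. Here they have
rational coefficients, and $M_n$ is a set carrying one generic cocycle.
The use of an invariant cocycle as an obstruction goes back to Cameron's
work on two-graphs~\cite{Ca}.

Theorem~\ref{thm:collapse} is proved in Section~\ref{sec:pairs}.
Sections~\ref{sec:modules} and~\ref{sec:invariant} contain the facts on
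permutation modules that we need. The structures $M_n$ are defined in
Section~\ref{sec:family}, and Theorem~\ref{thm:family} is proved in
Section~\ref{sec:commuting}.

\section{Generic pairs and ample generics}\label{sec:pairs}

We start with two facts about Baire category. The first is a form of
Effros' theorem (\cite{Ef}, see also~\cite[Section~2.2]{BK}).

\begin{theorem}[Effros]\label{thm:effros}
Let a Polish group $G$ act continuously on a Polish space, and let $y$
be a point with comeagre orbit. Then $s\mapsto sy$ is an open map from
$G$ onto $Gy$. In particular, if $y_l\in Gy$ and $y_l\to y$, then there
are $s_l\in G$ with $s_l\to 1$ and $y_l=s_ly$.
\end{theorem}

\begin{lemma}\label{lem:category}
Let $A,B$ be Polish spaces, let $A_0\subseteq A$ and $B_0\subseteq B$ be
comeagre, and let $f:A_0\to B_0$ be continuous, open and surjective. If
$O\subseteq A_0$ is comeagre in $A$ and $f(O)$ has the Baire property in
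$B$, then $f(O)$ is comeagre in $B$.
\end{lemma}
\emph{Proof.} Otherwise there is a non-empty open set $V\subseteq B$
such that $V\cap f(O)$ is meagre. A subset of a dense subspace is meagre
in the subspace if and only if it is meagre in the whole space. Also,
preimages of meagre sets under continuous open maps are meagre. Hence
$O\cap f^{-1}(V)$ is meagre in $A$. On the other hand, $f^{-1}(V)$ is
non-empty, so it equals $U\cap A_0$ for a non-empty open set
$U\subseteq A$. Then $O\cap f^{-1}(V)=O\cap U$ is not meagre, a
contradiction.
\cvd

For the rest of this section, $G$ is a Polish group acting continuously
on a Polish space $X$. We let $G$ act diagonally on $X^n$, and on
$X\times G$ by $s\cdot(x,h)=(sx,shs^{-1})$. The map
$$\Phi_n:X\times G\to X^n,\qquad \Phi_n(x,h)=(x,hx,\ldots,h^{n-1}x),$$
is continuous and $G$-equivariant. Given
$y=(y_1,\ldots,y_{n+1})\in X^{n+1}$, we consider its two faces
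$$y^-=(y_1,\ldots,y_n),\qquad y^+=(y_2,\ldots,y_{n+1}).$$
Observe that, for $h\in G$,
\begin{equation}\label{eq:fold}
hy^-=y^+\quad\textrm{if and only if}\quad y=\Phi_{n+1}(y_1,h),
\end{equation}
since both sides say that $hy_i=y_{i+1}$ for $1\leq i\leq n$.

The next lemma is the passage from uniqueness to existence.

\begin{lemma}\label{lem:existence}
Suppose that $X^n$ has a comeagre orbit $O_n$, and set
$$W=\Phi_n^{-1}(O_n),\qquad
Y=\{y\in X^{n+1}\mid y^-\in O_n\textrm{ and }y^+\in O_n\}.$$
Then $Y$ is comeagre in $X^{n+1}$, and $\Phi_{n+1}$ restricts to a
continuous open surjection from $W$ onto $Y$.
\end{lemma}
\emph{Proof.} The set $Y$ is the intersection of the preimages of $O_n$
under two coordinate projections, so it is comeagre. If $(x,h)\in W$,
then the faces of $\Phi_{n+1}(x,h)$ are $\Phi_n(x,h)$ and
$h\Phi_n(x,h)$, and both lie in $O_n$. Thus $\Phi_{n+1}(W)\subseteq Y$.

Let $y\in Y$. As $O_n$ is a single orbit, there is $h\in G$ with
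$hy^-=y^+$. By~(\ref{eq:fold}), we have $y=\Phi_{n+1}(y_1,h)$. Moreover
$\Phi_n(y_1,h)=y^-$, so $(y_1,h)\in W$. This proves surjectivity.

Now let $(x,h)\in W$ and $y=\Phi_{n+1}(x,h)$, and let $y(l)$ be a
sequence in $Y$ converging to $y$. To prove openness it suffices to lift
this sequence to a sequence in $W$ converging to $(x,h)$. Apply
Theorem~\ref{thm:effros} to each of the two faces. We obtain $s_l\to1$
and $t_l\to 1$ with
$$y(l)^-=s_ly^-,\qquad y(l)^+=t_ly^+.$$
Set $h_l=t_lhs_l^{-1}$. Then $h_l\to h$ and
$h_l\,y(l)^-=t_lhy^-=y(l)^+$. As in the previous paragraph,
$(y(l)_1,h_l)$ lies in $W$ and is mapped to $y(l)$. These points
converge to $(x,h)$.
\cvd

\begin{prop}\label{prop:general}
If $X\times G$ has a comeagre orbit $O$, then $\Phi_n(O)$ is a comeagre
orbit in $X^n$ for every $n\geq 1$.
\end{prop}
\emph{Proof.} By equivariance, $\Phi_n(O)$ is an orbit. In particular,
it is analytic and has the Baire property. We show by induction on $n$
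that it is comeagre. For $n=1$, apply Lemma~\ref{lem:category} to the
projection $\Phi_1:X\times G\to X$.

Assume that $O_n=\Phi_n(O)$ is comeagre, and let $W$ and $Y$ be as in
Lemma~\ref{lem:existence}. Since $W$ contains $O$, it is comeagre in
$X\times G$. By Lemma~\ref{lem:existence}, the map $\Phi_{n+1}:W\to Y$
satisfies the hypotheses of Lemma~\ref{lem:category}. Therefore
$\Phi_{n+1}(O)$ is comeagre.
\cvd

Theorem~\ref{thm:collapse} is the case of
Proposition~\ref{prop:general} in which $X=G$ and the action is
conjugation. Together with the results of~\cite{KR} quoted in
Section~\ref{sec:intro}, it has the following consequences.

\begin{cor}
Let $G$ be a Polish group with a generic pair. Then every subgroup of
$G$ of index less than $2^{\aleph_0}$ is open, and every homomorphism
from $G$ to a separable topological group is continuous.
\end{cor}

\begin{cor}
Let $\mathcal K$ be a Fra\"iss\'e class. If $\mathcal K_p^2$ has the
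joint embedding property and the weak amalgamation property, then so
does $\mathcal K_p^n$ for every $n$.
\end{cor}

\section{The cochain modules $\Q^{S^{j+1}}$}\label{sec:modules}

For a set $S$ and $j\geq 0$, let $C^j(S)$ be the space of all functions
$S^{j+1}\to\Q$. Define $\delta:C^j(S)\to C^{j+1}(S)$ by
$$(\delta f)(x_0,\ldots,x_{j+1})=
\sum_{i=0}^{j+1}(-1)^if(x_0,\ldots,\widehat{x_i},\ldots,x_{j+1}).$$
These maps play the role of the maps $\beta^\ast$ of~\cite{PS}. We have
$\delta\delta=0$, and $\delta$ commutes with pulling back along any map
of sets. We call $\kappa\in C^j(S)$ a \emph{$j$-cocycle} if
$\delta\kappa=0$, and we call $f$ a \emph{primitive} of $\kappa$ if
$\delta f=\kappa$. For $A\subseteq S$, we write $f|_A$ for the
restriction of $f$ to tuples from $A$.

\begin{prop}\label{prop:exact}
For $j\geq1$, every $j$-cocycle $\kappa$ on $S$ has a primitive. If a
group acts on $S$ preserving $\kappa$ and fixing a point, then the
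primitive can be chosen invariant.
\end{prop}
\emph{Proof.} We may assume that $S$ is non-empty. Take $a\in S$ and set
$$f(x_1,\ldots,x_j)=\kappa(a,x_1,\ldots,x_j).$$
The equation $(\delta\kappa)(a,x_0,\ldots,x_j)=0$ says that
$\delta f=\kappa$. If $a$ is a fixed point, then $f$ is invariant.
\cvd

\begin{lemma}\label{lem:extend}
Let $m\geq2$, let $\kappa$ be an $m$-cocycle on $S$ and let
$A\subseteq S$. Every primitive $f_0$ of $\kappa|_A$ extends to a
primitive of $\kappa$.
\end{lemma}
\emph{Proof.} Let $f$ be any primitive of $\kappa$. Then $f_0-f|_A$ is
an $(m-1)$-cocycle on $A$, so it equals $\delta u$ for some
$u\in C^{m-2}(A)$. Extend $u$ by zero to $S$. Then $f+\delta u$ is as
required.
\cvd

\section{Invariant cocycles for free abelian groups}\label{sec:invariant}

In this section $\Gamma=\Z^k$, with $k\geq1$. We show that in high
degree an invariant primitive exists even without a fixed point. The
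bound agrees with the dimensions of classifying spaces for families of
subgroups of $\Z^k$ found in~\cite{CMNP}. We need arbitrary stabilizers,
so we give a direct proof.

\begin{prop}\label{prop:vanishing}
Let $\Gamma$ act on a non-empty set $S$ with finitely many orbits, and
let $m\geq 2k$. Every $\Gamma$-invariant $m$-cocycle on $S$ has a
$\Gamma$-invariant primitive.
\end{prop}
\emph{Proof.} As $\Gamma$ is abelian, there are only finitely many point
stabilizers $H$. For each of them, let $H^+/H$ be the torsion subgroup
of $\Gamma/H$. Choose $N\geq 1$ with $NH^+\leq H$ for all $H$. Then
$H\cap N\Gamma=H^+\cap N\Gamma$, so $N\Gamma/(H\cap N\Gamma)$ is
torsion-free. An $N\Gamma$-invariant primitive can be averaged over
$\Gamma/N\Gamma$ to give a $\Gamma$-invariant one. Hence, replacing
$\Gamma$ by $N\Gamma$, we may assume that every $\Gamma/H$ is
torsion-free. By Proposition~\ref{prop:exact}, we may also assume that
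$\Gamma$ fixes no point.

Let $\mathcal P$ be the set of stabilizers of non-empty finite tuples
from $S$. Its members are intersections of point stabilizers. So
$\mathcal P$ is finite, and for $W\in\mathcal P$ we have
$\Gamma/W\cong\Z^{r(W)}$ with $1\leq r(W)\leq k$. If $W<W'$ are in
$\mathcal P$, then $r(W')<r(W)$.

Let $C$ be the rational chain complex with basis $S^{j+1}$ in degree
$j\geq 0$ and the usual boundary map. The complex of invariant cochains
is the $\Q$-dual of the complex of coinvariants $C_\Gamma$. It is
therefore enough to prove that $H_j(C_\Gamma)=0$ for $j\geq2k$.

For an upward closed set $\mathcal U\subseteq\mathcal P$, let
$C(\mathcal U)$ be the span of the tuples whose stabilizer lies in
$\mathcal U$. This is a $\Gamma$-subcomplex, because deleting an entry
can only enlarge a stabilizer. If $W$ is minimal in $\mathcal U$, then
$$D(W)=C(\mathcal U)/C(\mathcal U\setminus\{W\})$$
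has as a basis the tuples with stabilizer exactly $W$, and does not
depend on $\mathcal U$. Thus $C(\mathcal U)$ has a finite filtration
with quotients $D(W)$, for $W\in\mathcal U$. In each degree this
filtration splits as a filtration of $\Gamma$-modules.

We claim that
\begin{equation}\label{eq:DW}
H_j(D(W))=0\qquad\textrm{for }j\geq r(W).
\end{equation}
We use induction on $r=r(W)$. Let $\mathcal U$ be the set of members of
$\mathcal P$ containing $W$, and let
$\mathcal U'=\mathcal U\setminus\{W\}$. The complex $C(\mathcal U)$ is
spanned by all the tuples from the non-empty set of fixed points of $W$,
so it has no homology in positive degrees. Moreover,
$H_j(C(\mathcal U'))=0$ for $j\geq r-1$. Indeed, $\mathcal U'$ is empty
if $r=1$, and for $r>1$ we apply the inductive hypothesis to the
quotients of the filtration. Now~(\ref{eq:DW}) follows from the exact
sequence
$$H_j(C(\mathcal U))\to H_j(D(W))\to H_{j-1}(C(\mathcal U')).$$

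Next, $D=D(W)$ is a complex of free modules over
$\Q[\Gamma/W]=\Q[t_1^{\pm1},\ldots,t_r^{\pm1}]$. The exact sequence
$$0\to D\xrightarrow{\,t_1-1\,}D\to D/(t_1-1)D\to0$$
and~(\ref{eq:DW}) show that $D/(t_1-1)D$ has no homology in degrees
$j\geq r+1$. This quotient is free over the ring in the remaining
variables, so the argument can be repeated. After $r$ steps we get
$H_j(D(W)_\Gamma)=0$ for $j\geq 2r$, and in particular for $j\geq 2k$.

Since the filtration of $C=C(\mathcal P)$ splits in each degree, it
induces a filtration of $C_\Gamma$ with quotients $D(W)_\Gamma$. Hence
$H_j(C_\Gamma)=0$ for $j\geq2k$.
\cvd

We use this to approximate invariant cocycles by cocycles on finite
$\Gamma$-sets.

\begin{lemma}\label{lem:finite}
Let $S$ and $m$ be as in Proposition~\ref{prop:vanishing}, let $\kappa$
be an invariant $m$-cocycle on $S$, and let $E\subseteq S$ be finite.
There are a finite $\Gamma$-set $B$, an invariant $m$-cocycle $\kappa_B$
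on $B$ and an equivariant map $\pi:S\to B$ such that $\pi$ is injective
on $E$ and $\kappa_B(\pi x)=\kappa(x)$ for every $x\in E^{m+1}$.
\end{lemma}
\emph{Proof.} For $N\geq 1$, let $B$ be the finite set of
$N\Gamma$-orbits on $S$, and let $\pi$ be the quotient map. We claim
that, for $N$ sufficiently divisible, tuples $x,x'\in E^m$ in different
$\Gamma$-orbits have images in different $\Gamma$-orbits.

Since $E$ is finite, it suffices to treat one such pair. The claim is
clear if $x_i'\notin\Gamma x_i$ for some $i$. Otherwise write
$x_i'=\gamma_ix_i$. Let $L\leq\Gamma^m$ be the sum of the diagonal
subgroup and $\Gamma_{x_1}\times\cdots\times\Gamma_{x_m}$, where
$\Gamma_{x_i}$ is the stabilizer of $x_i$. Our assumption says that
$(\gamma_1,\ldots,\gamma_m)\notin L$. The tuples $\pi x$ and $\pi x'$
are in the same orbit exactly when
$(\gamma_1,\ldots,\gamma_m)\in L+N\Gamma^m$. The finitely generated
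abelian group $\Gamma^m/L$ is residually finite, and the claim follows.

Fix such an $N$. If $a\neq b$ are in $E$, then $(a,a,\ldots,a)$ and
$(a,b,\ldots,b)$ are in different orbits, as $m\geq2$. Hence
$\pi a\neq\pi b$.

Let $f$ be an invariant primitive of $\kappa$, given by
Proposition~\ref{prop:vanishing}. Define $f_B\in C^{m-1}(B)$ by
$f_B(\gamma\pi x)=f(x)$ for $\gamma\in\Gamma$ and $x\in E^m$, and by
zero on all other tuples. By the claim, $f_B$ is well defined, and it is
clearly invariant. Take $\kappa_B=\delta f_B$.
\cvd

\section{The family of structures $M_n$}\label{sec:family}

Fix $n\geq1$ and set $m=2n+1$.

\begin{defn}
A \emph{cocycle structure} is a set $S$ with an $m$-cocycle $\kappa_S$.
We regard it as a relational structure, with one $(m+1)$-ary relation
$\kappa_S(x)=q$ for each $q\in\Q$. For a group $\Lambda$, a
\emph{$\Lambda$-structure} is a cocycle structure with an action of
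$\Lambda$ by automorphisms. Embeddings of $\Lambda$-structures are
required to be equivariant. We allow the empty structure.
\end{defn}

\begin{lemma}\label{lem:amalgam}
If $\Lambda$ is finitely generated, then the finite $\Lambda$-structures
form a Fra\"iss\'e class.
\end{lemma}
\emph{Proof.} The class is closed under invariant substructures and has
countably many isomorphism types. Let $B_1$ and $B_2$ be members meeting
in a common invariant substructure $A$, possibly empty. Choose a
primitive $f_1$ of $\kappa_{B_1}$. By Lemma~\ref{lem:extend}, $f_1|_A$
extends to a primitive $f_2$ of $\kappa_{B_2}$. Let
$f\in C^{m-1}(B_1\cup B_2)$ extend both $f_1$ and $f_2$. Then $\delta f$
extends $\kappa_{B_1}$ and $\kappa_{B_2}$. So does its average over the
finite permutation group induced by $\Lambda$ on $B_1\cup B_2$, and this
average is an invariant cocycle. This proves amalgamation and joint
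embedding.
\cvd

\begin{defn}
We denote by $M_n=(\Omega,\kappa)$ the Fra\"iss\'e limit of the class of
finite cocycle structures (the case $\Lambda=1$ of
Lemma~\ref{lem:amalgam}), and we set $G_n=\Aut(M_n)$.
\end{defn}

Thus $M_n$ is the unique countable cocycle structure in which every
one-point extension of a finite substructure is realized. The next lemma
allows us to build group actions on $M_n$.

\begin{lemma}\label{lem:onepoint}
Let $S$ be a non-empty $\Lambda$-structure and let $A\subseteq S$ be
finite, not necessarily invariant. Let $A'=A\cup\{c\}$, with
$c\notin S$, be a cocycle structure extending $A$. Then $S$ extends to a
$\Lambda$-structure $S'=S\cup\Lambda c$, where $\Lambda c$ is a new free
orbit, which induces the given structure on $A'$.
\end{lemma}
\emph{Proof.} Choose $a\in S$, and let $S'\to S$ be the equivariant
retraction sending $\lambda c$ to $\lambda a$. The pull-back $\kappa'$
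of $\kappa_S$ is an invariant cocycle extending $\kappa_S$. The cocycle
$\kappa_{A'}-\kappa'|_{A'}$ vanishes on $A$. By Lemma~\ref{lem:extend},
it has a primitive $u$ with $u|_A=0$.

Let $T$ be the set of $m$-tuples from $A'$ in which $c$ occurs. The sets
$\lambda T$, for $\lambda\in\Lambda$, are pairwise disjoint, since
$\lambda c$ is the only point of the new orbit occurring in a tuple of
$\lambda T$. Define $u'\in C^{m-1}(S')$ by $u'(\lambda x)=u(x)$ for
$x\in T$, and by zero on all other tuples. Then $u'$ is invariant,
$u'|_S=0$ and $u'|_{A'}=u$. The required cocycle is
$\kappa'+\delta u'$.
\cvd

\begin{cor}\label{cor:actions}
Let $\Gamma=\Z^k$.
\begin{description}
\item[$(i)$] Every non-empty countable $\Gamma$-structure embeds in
$(M_n,\rho)$ for some $\rho\in\Hom(\Gamma,G_n)$.
\item[$(ii)$] The Fra\"iss\'e limit of the finite $\Gamma$-structures is
isomorphic to $(M_n,\rho)$ for some $\rho\in\Hom(\Gamma,G_n)$.
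\end{description}
\end{cor}
\emph{Proof.} For $(i)$, apply Lemma~\ref{lem:onepoint} repeatedly with
$\Lambda=\Gamma$. We obtain a countable chain whose union realizes every
one-point extension of each of its finite substructures.

For $(ii)$, let $A$ be a finite subset of the limit and let $A'$ be a
one-point extension of $A$. Choose a non-empty finite invariant set
$S\supseteq A$. Apply Lemma~\ref{lem:onepoint} with $\Lambda$ the image
of $\Gamma$ in $\Sym(S)$. The resulting $\Gamma$-structure $S'$ is
finite, so it embeds in the limit over $S$. Hence $A'$ is realized.
\cvd

\section{Generic commuting $k$-tuples for $M_n$}\label{sec:commuting}

Let $\Gamma=\Z^k$, with basis $e_1,\ldots,e_k$. We begin with the
positive half of Theorem~\ref{thm:family}. The passage from finite
approximations to a generic action is the usual one
(see~\cite{HHLS}, \cite{Ro}).

\begin{prop}\label{prop:positive}
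If $k\leq n$, then $\Hom(\Gamma,G_n)$ has a comeagre class.
\end{prop}
\emph{Proof.} Let $O$ be the set of $\rho$ such that $(M_n,\rho)$ is a
Fra\"iss\'e limit of the finite $\Gamma$-structures. By
Corollary~\ref{cor:actions}$(ii)$ and the uniqueness of the limit, $O$
is a single class. It is defined by the following countable family of
open conditions on $\rho$.
\begin{description}
\item[$(a)$] For each $a\in\Omega$: the orbit of $a$ is finite.
\item[$(b)$] For each finite substructure $A$ of $M_n$ and each finite
$\Gamma$-structure $B$ containing $A$ as an invariant substructure: if
$\rho$ agrees on $A$ with the action on $B$, then $B$ embeds in
$(M_n,\rho)$ over $A$.
\end{description}
(The hypothesis of the implication in $(b)$ is a clopen condition.) So
$O$ is a $G_\delta$ set, and it remains to show that it is dense.

Let $\rho\in\Hom(\Gamma,G_n)$ and let $F\subseteq\Omega$ be finite and
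non-empty. Set
$$S=\rho(\Gamma)F,\qquad E=F\cup\rho(e_1)F\cup\cdots\cup\rho(e_k)F.$$
As $m=2n+1\geq2k$, Lemma~\ref{lem:finite} gives a finite
$\Gamma$-structure $B$ and an equivariant map $\pi:S\to B$ whose
restriction to $E$ is an embedding of cocycle structures. Take
$\rho_0\in O$ and an equivariant embedding $\iota:B\to(M_n,\rho_0)$. By
homogeneity, $\iota\pi|_E$ extends to some $s\in G_n$. For $a\in F$ and
$1\leq i\leq k$, we have
$$\rho_0(e_i)\,s(a)=\iota\pi(\rho(e_i)a)=s(\rho(e_i)a).$$
Thus $s^{-1}\rho_0s$ lies in $O$, and its generators agree with those of
$\rho$ on $F$.
\cvd

We now come to the obstruction.

\begin{prop}\label{prop:negative}
If $k>n$, then $\Hom(\Gamma,G_n)$ has no dense class.
\end{prop}
\emph{Proof.} Set $d=n+1$, so that $d\leq k$ and $m+1=2d$. We write
$e_ia$ for $\rho(e_i)a$. Let $U_1$ be the set of $\rho$ which fix a
point of $\Omega$. Let $U_2$ be the set of $\rho$ for which there are
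$a_1,\ldots,a_d\in\Omega$ such that $e_ia_j=a_j$ for all distinct
$i,j\leq d$, and
\begin{equation}\label{eq:nonzero}
\kappa(a_1,e_1a_1,a_2,e_2a_2,\ldots,a_d,e_da_d)\neq0.
\end{equation}
Both sets are open and invariant under conjugation, and $U_1$ contains
the trivial homomorphism. It suffices to prove that $U_2$ is non-empty
and disjoint from $U_1$.

Suppose that $\rho\in U_1\cap U_2$. By Proposition~\ref{prop:exact},
$\kappa$ has a $\rho$-invariant primitive $f$. Let $x$ be the tuple
in~(\ref{eq:nonzero}). Let $x_i'$ and $x_i''$ be obtained from $x$ by
deleting its $(2i-1)$-th entry $a_i$ and its $2i$-th entry $e_ia_i$,
respectively. For $j\neq i$, the element $e_i$ fixes $a_j$, and it fixes
$e_ja_j$ because it commutes with $e_j$. Therefore $e_ix_i''=x_i'$, and
$$\kappa(x)=(\delta f)(x)=\sum_{i=1}^d\bigl(f(x_i')-f(x_i'')\bigr)=0.$$
This contradicts~(\ref{eq:nonzero}).

To find an element of $U_2$, let $S=\{1,\ldots,d\}\times\Z$. For
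$i\leq d$, let $e_i$ send $(i,t)$ to $(i,t+1)$ and fix the other points.
For $i>d$, let $e_i$ act trivially. Denote the standard basis of
$\Q^{2d}$ by $u_1,w_1,\ldots,u_d,w_d$, and set
$$\varphi(i,t)=u_i+tw_i,\qquad
\kappa_S(x_0,\ldots,x_m)=\det(\varphi(x_0),\ldots,\varphi(x_m)).$$
For $i\leq d$, the action of $e_i$ is induced by the linear map which
sends $u_i$ to $u_i+w_i$ and fixes the other basis vectors. This map has
determinant $1$, so $\kappa_S$ is invariant.

The number $(\delta\kappa_S)(x_0,\ldots,x_{m+1})$ is the expansion,
along the first row, of the determinant with columns
$(1,\varphi(x_j))$. That row is the sum of the rows of
$u_1,\ldots,u_d$, so the determinant is zero. Thus $S$ is a
$\Gamma$-structure. For $a_i=(i,0)$, the value of $\kappa_S$ on the
tuple in~(\ref{eq:nonzero}) is
$$\det(u_1,u_1+w_1,\ldots,u_d,u_d+w_d)=1.$$
By Corollary~\ref{cor:actions}$(i)$, $S$ embeds in some $(M_n,\rho)$,
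and then $\rho\in U_2$.
\cvd

Propositions~\ref{prop:positive} and~\ref{prop:negative} together prove
Theorem~\ref{thm:family}.

\section{Non-meagre classes}\label{sec:local}

Say that $G$ has \emph{locally generic $k$-tuples densely} if the union
of the non-meagre classes is dense in $G^k$. In
Lemma~\ref{lem:existence} it was essential that the two faces lie in the
\emph{same} orbit. We close by showing that, without this, the hierarchy
can break down at any level. We use a theorem of Golod~\cite{Go}: for
every $n\geq 1$ there is an infinite group on $n+1$ generators in which
every subgroup on $n$ generators is finite.

\begin{prop}\label{prop:golod}
For every $n\geq1$ there is a closed permutation group of countable
degree which has locally generic $k$-tuples densely for $k\leq n$, but
not for $k=n+1$.
\end{prop}
\emph{Proof.} Let $\Lambda$ be Golod's group and let $\Sigma=\Sym(\N)$.
Let $G$ be the group of permutations of $\Lambda\times\N$ of the form
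$(v,a)\mapsto(\lambda v,f_v(a))$, with $\lambda\in\Lambda$ and
$f_v\in\Sigma$. It is closed, and the kernel $K=\Sigma^\Lambda$ of
$G\to\Lambda$ is open, normal and of countable index. Hence the class of
a tuple is meagre if and only if its $K$-orbit is meagre.

Fix $\lambda_1,\ldots,\lambda_k\in\Lambda$, and let $U\subseteq G^k$ be
the clopen set of tuples lying over them. A point of $U$ is a labelling
by $\Sigma$ of the edges $v\to\lambda_iv$ of a directed multigraph on
$\Lambda$. An element $(s_v)$ of $K$ changes the label $f$ of an edge
$v\to w$ into $s_wfs_v^{-1}$.

In each connected component choose a root and a spanning tree, with edge
set $T$, and let $R$ be the set of the remaining edges. Record the
labels on $T$ and, for each edge of $R$, the product of the labels
around its fundamental loop at the root. This is a homeomorphism from
the space of labellings of the component onto $\Sigma^T\times\Sigma^R$.
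It takes the $K$-orbits to the sets $\Sigma^T\times O$, where $O$ is a
diagonal conjugacy class in $\Sigma^R$.

If $k\leq n$, then all components are finite. The group $\Sigma$ has
ample generics (see~\cite{KR}), and a countable product of comeagre sets
is comeagre. So $K$ has a comeagre orbit in each such $U$.

Now let $k=n+1$ and let the $\lambda_i$ generate $\Lambda$. There is one
component. It has infinitely many disjoint cycles, because $\lambda_1$
has finite order, and so $R$ is infinite. For $f\in\Sigma^R$ and
$a\in\N$, set $I_a(f)=\{e\in R\mid f_e(a)=a\}$. The countable family
$\{I_a(f)\mid a\in\N\}$ depends only on the class of $f$. The map
$I_0:\Sigma^R\to2^R$ is continuous and open, so the preimage of a
countable set is meagre. Hence every class in $\Sigma^R$ is meagre, and
so is every class of $G^{n+1}$ which meets $U$.
\cvd

\end{document}
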